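# Complex hyperbolic reflection lattices up to dimension fifteen

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Few lattices in $PU(n,1)$ generated by complex reflections are known when $n$ is large. Allcock constructed examples for $n\le5$ and $n=7$ in [A1], and for $n=5,9,13$ in [A2]. Dimension 13 has been the record since 2000, and it is still the largest known dimension in the recent paper of Basak and McCammond [BM]. Whether examples exist in every dimension is an open question [MPP].

Basak [B2] found a further example in $PU(9,1)$, the reflection group of the $(1+i)$-modular $\mathbb Z[i]$-lattice $L$ of signature $(9,1)$. He proved that it is generated by thirteen reflections and that its index in $P\operatorname{Aut}L$ is at most $2^9|\operatorname{Aut}\mathsf{BW}|$, where $\mathsf{BW}$ is the Gaussian Barnes–Wall lattice.

We go beyond dimension 13, and we determine Basak's index. Let $E=\mathbb Z[\omega]$ be the Eisenstein integers, and let $I_{n,1}$ be $E^{n+1}$ with the form $-|x_0|^2+|x_1|^2+\dots+|x_n|^2$.

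**Theorem A.** *For $5\le n\le 15$, the group $U(n,1;E)=\operatorname{Aut}I_{n,1}$ is generated by complex reflections in vectors of norm 1 and 2. In particular, $PU(14,1)$ and $PU(15,1)$ contain arithmetic lattices generated by complex reflections.*

The lattices $I_{n,1}$ with $n\le4$ and $n=7$ were treated in [A1]. We do not claim that 15 is optimal.

**Theorem B.** *The reflection group of Basak's lattice $L$ is all of $\operatorname{Aut}L$. Thus his thirteen reflections generate $\operatorname{Aut}L$.*

The proofs in [A1, A2, B2] need a definite lattice of small covering radius. For Theorem A we use a covering argument only in rank three, and then induct on the rank. In each step, Siegel's formula and a Lefschetz theorem show that a certain hyperplane arrangement in the ball is connected. These hyperplanes are usually not mirrors. Connectedness then transfers generation by reflections from their stabilizers to the whole group. The use of divisors with positive normal bundle is in the spirit of Nori [N]. All numerical checks can be done on a pocket calculator.

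## 2. Lattices and cusps

Put $\theta=\sqrt{-3}$ and $\zeta=e^{\pi i/3}$, and let $\chi$ be the nontrivial character mod 3. We often use that $\operatorname{Tr}:E\to\mathbb Z$ is onto.

In §§2–6, a *lattice* $M$ is a free $E$-module of finite rank with a nondegenerate $E$-valued Hermitian form, linear in the first variable. It is *Lorentzian* if its signature is $(\operatorname{rk}M-1,1)$. Write $h(x)=\langle x,x\rangle$, let $M^\vee$ be the dual, and let $\det M$ be the absolute value of the Gram determinant. A *class* is an element $c\in M^\vee/M$. Its norm $h(c)$ is defined mod $\mathbb Z$.

Let $\Gamma(M)$ be the group of isometries acting trivially on $M^\vee/M$. Let $R(M)$ be its normal subgroup generated by the reflections
$$x\mapsto x-(1-\xi)\langle x,r\rangle r\quad(h(r)=1,\ \xi^6=1),\qquad x\mapsto x-\langle x,r\rangle r\quad(h(r)=2),$$
where $r\in M$. Call $M$ **good** if $R(M)=\Gamma(M)$. Theorem A says that $I_{n,1}$ is good.

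For primitive $v\in M^\vee$ of positive norm, put $K_v=M\cap v^\perp$. Orthogonal projection $M^\vee\to K_v^\vee$ is onto, with kernel $Ev$. It follows that
$$\det K_v=h(v)\det M,\qquad \operatorname{Stab}_{\Gamma(M)}(v)=\Gamma(K_v).\tag{1}$$
So if $K_v$ is good, this stabilizer lies in $R(M)$.

Let $\nu_p(M)$ be the rank of the Gram matrix modulo a prime above $p$. Then $M_p=M\otimes\mathbb Z_p$ has unimodular orthogonal summands of every rank up to $\nu_p(M)$. Passing to a primitive sublattice of corank one lowers $\nu_p$ by at most 2.

A null vector $\rho\in M$ is *split* if $\langle M,\rho\rangle=E$. Then $M=\Lambda\perp(E\rho^*+E\rho)$, where $h(\rho^*)=0$ and $\langle\rho^*,\rho\rangle=1$. Write $(x;\alpha,\gamma)=x+\alpha\rho^*+\gamma\rho$. The group $\Gamma(M)$ contains the *translations*
$$T_{\lambda,a}(x;\alpha,\gamma)=(x+\alpha\lambda;\ \alpha,\ \gamma-\langle x,\lambda\rangle+\alpha a),$$
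where $\lambda\in\Lambda$, $a\in E$ and $\operatorname{Tr}a=-h(\lambda)$. Part (b) of the next lemma follows the method of [A1].

**Lemma 1.** *Let $\rho\in M$ be split.*

*(a) For a class $c$ and $t\equiv h(c)$, the set $\{u\in c: h(u)=t,\ \langle u,\rho\rangle=1\}$ is nonempty and is one orbit of the translations.*

*(b) If $\nu_2(M),\nu_3(M)\ge3$, then $R(M)$ contains all translations and an element multiplying $\rho$ by $\bar\zeta$.*

*Proof.* (a) The norm of $(x;1,\gamma)$ is $h(x)+\operatorname{Tr}\gamma$, so the set is nonempty. To send $(x;1,\gamma)$ to $(x';1,\gamma')$, take $\lambda=x'-x$ and $a=\gamma'-\gamma+\langle x,\lambda\rangle$.

(b) Let $q$ be the $\zeta$-reflection in $\rho^*+\zeta\rho$ followed by the reflection in $\rho^*+\rho$. Then $q\rho=\bar\zeta\rho$ and $q\rho^*=\bar\zeta(\rho^*-\theta\rho)$. Hence $q^6=T_{0,-6\theta}$ and $[q,T_{\lambda,*}]=T_{(\zeta-1)\lambda,*}$. As $R(M)$ is normal and $\zeta-1$ is a unit, $R(M)$ contains some $T_{\lambda,*}$ for every $\lambda$. So it contains $[T_{\lambda,*},T_{\omega\lambda,*}]=T_{0,\pm h(\lambda)\theta}$. By hypothesis, 6 and the norms of $\Lambda$ have greatest common divisor 1. Thus $T_{0,\theta}\in R(M)$. ∎

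We use strong approximation for indefinite special unitary groups [PR].

**Lemma 2.** *Let $J$ be Lorentzian of rank at least 3, with $\nu_p(J)\ge2$ for $p\ne3$. Suppose the quadratic space $J/\theta J$ over $\mathbb F_3$ contains a hyperbolic plane, as it does if $\nu_3(J)\ge3$. Then $J$ has a split vector.*

*Proof.* The hypotheses give a unimodular hyperbolic plane in each $J_p$. By Meyer's theorem $J$ has a null vector $z\neq0$, and $z$ is split in $J_p$ for almost all $p$. At each remaining prime, Witt's theorem gives $g_p\in SU(J\otimes\mathbb Q_p)$ with $g_pz$ split. Choose $g\in SU(J\otimes\mathbb Q)$ close to these $g_p$ and integral at all other primes. Then $gz$ is split. ∎

**Lemma 3.** *Let $K$ be Lorentzian with $\nu_p(K)\ge3$ for all $p$, and let $\rho,\rho'\in K$ be split. Suppose $y,y'\in K^\vee$ have the same class and the same positive norm, and $\langle y,\rho\rangle=\langle y',\rho'\rangle=1$. Then $y'\in\Gamma(K)y$.*

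*Proof.* We first show that $\rho'\in\Gamma(K_p)\rho$. If $\langle\rho,\rho'\rangle$ is a unit, use an isometry of the unimodular plane they span. Otherwise choose $w\in K_p$ with $\langle w,\rho\rangle=1$ and $\langle w,\rho'\rangle$ a unit. Choose $a\in E_p$ with $\operatorname{Tr}a=-h(w)$. When $E_p=\mathbb Z_p\times\mathbb Z_p$, take $a$ supported on a factor where $\langle\rho,\rho'\rangle$ is not a unit. Then $w+a\rho$ is null and has unit products with both $\rho$ and $\rho'$, so the first case applies twice.

The local version of Lemma 1(a) now gives $g_p\in\Gamma(K_p)$ with $g_py=y'$. Witt's theorem gives a rational isometry $g$ with $gy=y'$. Let $G=U(y^\perp)$, and let $\mathcal K_p$ be the stabilizer of $y$ in $\Gamma(K_p)$.

The lattice $K_p\cap y^\perp$ has a vector of unit norm, so $\det\mathcal K_p$ contains all units of norm 1. Since $E$ is a principal ideal domain and $y^\perp$ is indefinite, strong approximation gives $G(\mathbb A_f)=G(\mathbb Q)\prod_p\mathcal K_p$. Write $g^{-1}g_p=g_0k_p$ accordingly. Then $gg_0\in\Gamma(K)$ sends $y$ to $y'$. ∎

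## 3. Connected arrangements

For a Lorentzian lattice $K$ of rank $m$, let $\mathbb B(K)$ be the ball of negative lines. Its tautological line bundle $\mathcal L$ has Chern form $\Omega=-\frac{i}{2\pi}\partial\bar\partial\log(1-|z|^2)$. Let $Z$ be a locally finite sum of rational hyperplanes, consisting of finitely many orbits of a neat arithmetic group $\Delta$. Define its *slope* by
$$\mu(Z)=\int_{\Delta\backslash Z}\Omega^{m-2}\Big/\int_{\Delta\backslash\mathbb B(K)}\Omega^{m-1}.$$
This does not depend on $\Delta$. Put
$$A_m=\frac{(2\pi/\sqrt3)^m}{(m-1)!}.$$

The next lemma is a standard form of Siegel's formula; compare [K]. We derive the constant because its exact value matters.

**Lemma 4.** *Let $m\ge3$, let $c$ be a class of $K$, and let $s>0$ satisfy $s\equiv h(c)$. Let $Y$ be the set of primitive vectors of $K^\vee$ with class $c$ and norm $s$. Then*
$$\mu\Big(\sum_{y\in Y}y^\perp\Big)=\frac{A_ms^{m-1}}{\det K}\,\delta,\qquad\delta=\prod_p\delta_p.$$
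*Here $\delta_p$ is the limit, as $j\to\infty$, of $p^j$ times the proportion of $y\in c+K_p$ that are primitive in $K_p^\vee$ and satisfy $h(y)\equiv s\bmod p^j$.*

*Proof.* Let $G=SU(K\otimes\mathbb R)$. Siegel's mean value formula says that
$$\int_{G/\Delta}\sum_{y\in Y}\varphi(gy)\,dg=\frac{\delta}{(\sqrt3/2)^m\det K}\int_{h=s}\varphi\,\frac{dy}{dh},$$
where $dg$ is the invariant probability measure and $dy$ is Lebesgue measure. This follows from strong approximation and the fact that $SU(K)$ and $SU(y^\perp)$ have Tamagawa number 1 [W].

The average of the $G$-translates of our divisor is an invariant current, and hence equals $\mu\Omega$. Evaluate it on a disc of radius $\varrho$ in the first coordinate axis. The integral of $\Omega$ over this disc is $\varrho^2/(1-\varrho^2)$. The hyperplane $y^\perp$ meets the disc when $|y_0|<\varrho|y_1|$. Using the coordinates $|y_j|^2$ and putting $w=|y_1|^2-|y_0|^2$, this set of $y$ has measure
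$$\pi^m\frac{\varrho^2}{1-\varrho^2}\int_0^s w\,\frac{(s-w)^{m-3}}{(m-3)!}\,dw=\frac{\varrho^2}{1-\varrho^2}\cdot\frac{\pi^ms^{m-1}}{(m-1)!}.\qquad∎$$

**Lemma 5.** *(a) For a unimodular lattice of rank $a\ge2$, the densities are as follows.*

- *Let $p\ne3$ and $\eta=\chi(p)/p$. Then $\delta_p=1-\eta^a$ if $p\nmid s$, and $\delta_p=(1-\eta^a)(1-\eta^{a-1})$ if $p\mid s$.*
- *Let $a=2j+1$. Then $\delta_3=1\pm3^{-j}$ if $3\nmid s$, and $\delta_3=1-3^{-2j}$ if $3\mid s$.*
- *Let $a=4$, with Gram determinant $\equiv1\bmod3$. Then $\delta_3=8/9$ if $3\nmid s$, and $\delta_3=32/27$ if $3\mid s$.*

*(b) If $\nu_p(K)\ge a$, then $\delta_p$ is at least the smallest unimodular density in rank $a$.*

*(c) If $K_p^\vee/K_p\cong E_p/d$ for an integer $d$ divisible by $p$, and $c$ generates this module, then $\delta_p=1$.*

*Proof.* For (a), apply Hensel's lemma to the usual counts of solutions over finite fields. For (b), split off a unimodular summand of rank $a$ and fix the other component of $y$. For (c), write $K_p=U\perp\langle d_0\rangle$, with $U$ unimodular and $d_0/d$ a unit. The last component of $y$ has norm $|x_0|^2(1/d_0+\operatorname{Tr}w+d_0|w|^2)$, where $x_0$ is a fixed unit and $w$ ranges over $E_p$. The function $\operatorname{Tr}w+d_0|w|^2$ is uniformly distributed on $\mathbb Z_p$, and every such $y$ is primitive. ∎

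As a check, these lemmas give slopes 4 and 75 for the mirrors of norm 1 and 2 in $\mathbb B(I_{4,1})$. These are the weights of the corresponding Borcherds products in [AF].

Now let $M$ be Lorentzian of rank $m+1\ge4$. A *family* $\mathcal V_i$ is the set, assumed nonempty, of all primitive $v\in M^\vee$ with a given norm $t_i>0$ and with class in a given set $C_i$ stable under $E^\times$. Two vectors *cross* if they span a positive definite plane. Equivalently, their hyperplanes are distinct and meet in $\mathbb B(M)$.

For $v\in\mathcal V_i$, let $W_{ij}(v)$ be the slope of the divisor cut on $\mathbb B(K_v)$ by the other hyperplanes of $\mathcal V_j$. Put $d_i=t_i\det M=\det K_v$.

Fixing the class $c'$ of $v'$ and the product $\beta=\langle v',v\rangle$ confines $v'$ to one coset of $K_v$. If $h(v')=t_j$, the projection of $v'$ to $K_v^\vee$ has norm $t_j-|\beta|^2/t_i$. If this projection is primitive, so is $v'$. Each hyperplane comes from six vectors, so Lemma 4 gives
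$$W_{ij}(v)\ \ge\ \frac{A_m}{d_i^{\,m}}\cdot\frac16\sum_{(c',\beta)}\delta\,e^{m-1},\qquad e=d_i\Big(t_j-\frac{|\beta|^2}{t_i}\Big).\tag{2}$$
The sum is over $c'\in C_j$ and $\beta\in\langle c',v\rangle+E$ with $e>0$. The density $\delta$ depends on the term, and is taken for $K_v$ with $s=e/d_i$.

**Proposition 6.** *Take finitely many families with distinct norms. Suppose there are positive integers $f_i$ such that*
$$\sum_jf_jW_{ij}(v)>f_i\qquad\text{for all }i\text{ and all }v\in\mathcal V_i.\tag{3}$$
*Then the crossing graph on $\bigcup\mathcal V_i$ is connected.*

*Proof.* Choose a neat subgroup $\Delta$ of finite index in $\Gamma(M)$, and put $X=\Delta\backslash\mathbb B(M)$. It has dimension $m\ge3$. By Baily–Borel, some $\mathcal L^\ell$ embeds $X$ in projective space, with closure obtained by adding finitely many points. Let $D$ be the divisor on $X$ whose pullback to the ball is the sum of our hyperplanes with multiplicities $f_i$.

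Let $H$ be the hyperplane of $v\in\mathcal V_i$. The map $X_H=\Delta_H\backslash H\to X$ is a proper immersion with normal bundle $\mathcal L^{-1}$. So $\mathcal O(D)$ pulls back to $\mathcal L^{-f_i}\otimes\mathcal O(Z)$, where $Z$ has slope $\sum_jf_jW_{ij}(v)$.

Let $S$ be a general two-dimensional linear section of the closure of $X$. It misses the cusps, so it is a smooth projective surface in $X$. By [FL, Theorem 1.1], $S$ is connected, $\pi_1S\to\pi_1X$ is onto, and the preimage $C$ of $S$ in $X_H$ is an irreducible curve. A sub-ball quotient of dimension $j$ has projective degree $\ell^j\int\Omega^j$ by [M]. Therefore
$$\deg_C\mathcal O(D)=\ell^{m-2}\Big(\sum_jf_jW_{ij}(v)-f_i\Big)\int_{X_H}\Omega^{m-1}>0.$$

Thus $D_S=D|_S$ has positive degree on each of its components. Hence $D_S^2>0$, and some multiple of $D_S$ is base-point free [L, Example 1.2.30]. So its support is the preimage of a hyperplane under a morphism from $S$ with two-dimensional image. By [FL, Theorem 2.1], such a preimage is connected and its fundamental group maps onto $\pi_1S$.

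It follows that the preimage of $D_S$ in the ball is connected. This preimage lies in the locally finite union of our hyperplanes and meets each of them. ∎

## 4. The inductive step

**Proposition 7.** *Let $\mathcal V$ be a family of norm $t<1$ whose classes are the unit multiples of one class $c$. If its crossing graph is connected and every $K_v$ is good, then $M$ is good.*

*Proof.* Suppose $v,v'\in\mathcal V\cap c$ cross. Put $r=v'-v\in M$ and $\kappa=\langle r,v\rangle\in E$. Then $h(r)=-\operatorname{Tr}\kappa$. Crossing means $|t+\kappa|<t$, so
$$|\kappa|^2<-t\operatorname{Tr}\kappa<-\operatorname{Tr}\kappa.$$
Thus $|1+\kappa|<1$, which forces $\kappa=-1$ and $h(r)=2$. The reflection in $r$ takes $v$ to $v'$. So $R(M)$ is transitive on $\mathcal V\cap c$. By (1) it also contains the stabilizers. ∎

**Proposition 8.** *Let $\mathcal V$ be a union of families with connected crossing graph. Assume:*

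*(a) every $K_v$ is good and has $\nu_p(K_v)\ge3$ for all $p$;*

*(b) if $v,v'\in\mathcal V$ cross, then $K_v\cap K_{v'}$ has a split vector;*

*(c) there is $u_0\in\mathcal V$ such that, for each $v\in\mathcal V$, some $\beta\in\langle u_0,v\rangle+E$ has $|\beta|^2<h(u_0)h(v)$.*

*Then $M$ is good.*

*Proof.* Let $\mathcal U\subset\mathcal V$ consist of the vectors with the same class and norm as $u_0$. For split $\rho\in M$, Lemma 1 shows that the vectors $u\in\mathcal U$ with $\langle u,\rho\rangle=1$ lie in a single $R(M)$-orbit. Call it $\psi(\rho)$.

Fix $v\in\mathcal V$, and choose $\beta$ as in (c). Split vectors of $K_v$ exist by Lemma 2. Let $\rho,\rho'$ be two of them. Since $\langle M,v\rangle=E$, some vector in $u_0+M$ has product $\beta$ with $v$. Change its component in a hyperbolic plane of $K_v$ containing $\rho$. This produces $u\in\mathcal U$ with
$$\langle u,v\rangle=\beta,\qquad\langle u,\rho\rangle=1.$$
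Construct $u'$ from $\rho'$ in the same way. Then $u-u'\in K_v$, and the projections of $u,u'$ to $K_v^\vee$ have equal positive norms. By Lemma 3, an element of $\Gamma(K_v)\subset R(M)$ takes $u$ to $u'$.

So $\psi(\rho)=\psi(\rho')$, and we may call this orbit $\psi(v)$. By (b) and connectedness, $\psi(v)$ is independent of $v$. The construction is $\Gamma(M)$-equivariant, so this $R(M)$-orbit is $\Gamma(M)$-stable. The stabilizers of its points lie in $R(M)$ by (a) and (1). Hence $\Gamma(M)=R(M)$. ∎

**Remark 9.** By Lemma 2, condition (b) holds if every $K_v$ has $\nu_3\ge5$ and $\nu_p\ge4$ for all $p$. Condition (c) holds if all $t_it_j>1/3$, because $E$ has covering radius $1/\sqrt3$.

## 5. The base case

Say that a Lorentzian lattice $M$ has *type $(k,d)$* if it has rank $k$ and $M^\vee/M\cong E/d$, where $d$ is a positive integer. The next proof uses height reduction, as in [A1, A2, B2].

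**Proposition 10.** *Every lattice of type $(3,7)$ is good.*

*Proof.* Lemma 2 gives a split vector $\rho$. Here $\Lambda$ is $E$ with the form $7|x|^2$.

Consider the closed discs
$$\{\lambda\in\mathbb C:7|\alpha\lambda-\sigma|^2\le1\},\qquad\alpha\in\{1,\theta,2\},\quad\sigma\in E\text{ coprime to }\alpha.$$
We claim that they cover $\mathbb C$. By symmetry it suffices to cover the triangle with vertices $P_1=0$, $P_2=\omega/\theta$, $P_3=1/2$. The boundaries of the three discs centred at these points all pass through $\lambda_0=(5+\theta)/14$. For a convex combination $\lambda=\sum a_iP_i$,
$$\sum a_i\big(|\lambda-P_i|^2-|\lambda_0-P_i|^2\big)=-|\lambda-\lambda_0|^2\le0,$$
which proves the claim. The discs with $\alpha=2$ are pairwise disjoint. So the open set missed by the other discs lies in their interiors.

Let $z\in\Gamma(M)\rho$ have $\langle z,\rho\rangle\ne0$, and write $x=z/\langle z,\rho\rangle=(\lambda;1,*)$. Choose a disc containing $\lambda$, with $\lambda$ in its interior if $\alpha=2$. Coprimality of $\sigma$ and $\alpha$ lets us solve $7|\sigma|^2+\operatorname{Tr}(\alpha\bar\gamma)=1$. So there is a vector $r=(\sigma;\alpha,\gamma)$ of norm 1. Put $y=\alpha\langle x,r\rangle$. Computing $h(x-r/\alpha)$ gives
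$$\operatorname{Re}y=\tfrac12\big(1-7|\alpha\lambda-\sigma|^2\big)\in[0,\tfrac12].$$
Also $y\neq0$, since all norms in $M\cap z^\perp$ are multiples of 7.

If $\alpha\ne2$, changing $\gamma$ moves $y$ by any element of $\theta\mathbb Z$, so we can arrange $|\operatorname{Im}y|\le\sqrt3/2$. If $\alpha=2$, we can move $y$ by $2\theta\mathbb Z$ and arrange $|\operatorname{Im}y|\le\sqrt3$, and in this case $\operatorname{Re}y>0$. In both cases $|\xi-y|<1$ for one of $\xi=\zeta^{\pm1}$. The $\xi$-reflection in $r$ multiplies $|\langle z,\rho\rangle|$ by $|\xi-y|$.

By descent, $R(M)$ moves $z$ to a unit multiple of $\rho$. By Lemma 1, every coset of $R(M)$ in $\Gamma(M)$ therefore contains an element fixing $\rho$ and $\rho^*$. This element acts on $\Lambda$ by a unit congruent to 1 mod 7, so it is trivial. ∎

## 6. Proof of Theorem A

### 6.1. Cyclic discriminants

Let $M$ have type $(m+1,d)$. A generating class has norm $a/d$ with $\gcd(a,d)=1$. If $3\mid d$, the residue $a\equiv\pm1\bmod3$ is an invariant, which we record as a superscript on the type.

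Call $d'>0$ *admissible* if it is coprime to $d$ and, when $3\mid d$, congruent to $a$ mod 3. Then some class has norm $d'/d$. All our lattices have split vectors, so the primitive vectors of norm $d'/d$ in $M^\vee$ form a nonempty family $\mathcal V(d')$.

For $v\in\mathcal V(d')$, the lattice $K_v$ has type $(m,d')$. Indeed, $M$ is unimodular at the primes dividing $d'$, and the projection of any $w\in M$ with $\langle w,v\rangle=1$ generates $K_v^\vee/K_v$. This projection has norm $-d/d'$ mod $\mathbb Z$. So if $3\mid d'$, the sign of $K_v$ is $-d\bmod3$.

For the families $\mathcal V(d_i)$, the map $(c',\beta)\mapsto b=d\beta$ identifies the terms of (2) with the $b\in E$ such that $|b|^2<d_id_j$ and $|b|^2\equiv d_id_j\bmod d$. Hence
$$W_{ij}\ \ge\ \frac{A_m}{d_i^{\,m}}\cdot\frac16\sum_b\delta\,e^{m-1},\qquad e=\frac{d_id_j-|b|^2}{d}.\tag{4}$$
There are $6r(N)$ elements $b$ of norm $N>0$, where $r(N)=\sum_{j\mid N}\chi(j)$. If $p\mid d_i$ and $b$ is coprime to $p$, then $\delta_p=1$ by Lemma 5(c).

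The values $L(3,\chi)=4\pi^3/(81\sqrt3)$ and $\sum j^{-4}=\pi^4/90$ give
$$A_3\prod_{p\ne3}(1-\chi(p)p^{-3})=A_4\prod_{p\ne3}(1-p^{-4})=27.\tag{5}$$

### 6.2. Types $(4,8)$ and $(4,9)^+$

Take the vectors of norm $t=7/d$ in the unit multiples of one class. Their complements have type $(3,7)$. In (2), keep the six terms in which $\beta$ is a unit multiple of $t-1$. They have $e=14-d$ and $\delta_7=1$. Lemma 5 and (5) give
$$d=8:\quad W\ge\tfrac{27}{342}\cdot36\cdot\tfrac34\cdot\tfrac89=\tfrac{36}{19},\qquad d=9:\quad W\ge\tfrac{27}{342}\cdot25\cdot\tfrac{24}{25}\cdot\tfrac23=\tfrac{24}{19}.$$
Both types are good by Propositions 6, 7 and 10.

### 6.3. Type $(5,17)$

Take $d_1=9$ and $d_2=8$. The complements have the two types just treated. The complete list of terms in (4) is:

| $d_id_j$ | $N$ | $r(N)$ | $e$ |
|---|---|---|---|
| 81 | 13, 64 | 2, 1 | 4, 1 |
| 72 | 4, 21 | 1, 2 | 4, 3 |
| 64 | 13 | 2 | 3 |

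A lattice of type $(4,8)$ has Gram determinant $-8\equiv1\bmod3$. Lemma 5(b) gives $\delta_3\ge2/3$ for type $(4,9)$ and $\delta_2\ge27/32$ for type $(4,8)$. Using these two bounds where Lemma 5(c) does not apply, we obtain
$$W_{11}\ge\tfrac{27}{9^4}\big(2\cdot4^3\cdot\tfrac98\big)=\tfrac{144}{243},\qquad W_{12}\ge\tfrac{27}{9^4}\big(4^3\cdot\tfrac98+2\cdot3^3\cdot\tfrac23\big)=\tfrac{108}{243},$$
$$W_{22}\ge\tfrac{27}{8^4}\cdot\tfrac{16}{15}\big(2\cdot3^3\cdot\tfrac{32}{27}\big)=\tfrac{36}{80},\qquad W_{21}\ge\tfrac{27}{8^4}\cdot\tfrac{16}{15}\big(4^3\cdot\tfrac89\cdot\tfrac{27}{32}+2\cdot3^3\cdot\tfrac{32}{27}\big)=\tfrac{63}{80}.$$
So (3) holds with $f_1=f_2=1$. Condition (a) of Proposition 8 is clear.

For (b), the determinant of $J=K_v\cap K_{v'}$ divides $e$, so $J_p$ is unimodular of rank 3 when $p\nmid e$. If $e=4$, then $J$ has corank one in a lattice of type $(4,9)$, so $\nu_2(J)\ge2$. If $e=3$, then $J$ has corank one in a lattice $K$ of type $(4,8)$. The space $K/\theta K$ is a sum of two hyperbolic planes, so its hyperplane $J/\theta J$ contains a hyperbolic plane. Lemma 2 applies in every case.

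For (c), take $u_0\in\mathcal V(9)$. Exactly 18 elements of the field $E/17$ have any given nonzero norm. Each of the first two rows of the table supplies 18 elements $b$. They are distinct mod 17 because $|b|\le8$. So every required residue has a representative with $|b|^2<9d_j$.

Thus type $(5,17)$ is good.

### 6.4. Ranks 6 to 15

In all remaining steps, Remark 9 applies. It therefore suffices to verify (3) for families whose complements are already known to be good.

The complements of rank 5 or 6 have $\nu_2,\nu_3\ge5$ and all $\nu_p\ge4$. By Lemma 5(b),
$$\delta\ge\tfrac89\cdot\tfrac{31}{32}\cdot\tfrac{15}{16}\prod_{p\ge5}(1-p^{-3})(1-p^{-4})>0.79.$$
The complements of rank at least 7 have $\nu_2,\nu_3\ge7$ and all $\nu_p\ge6$. For these,
$$\delta\ge\tfrac{26}{27}\cdot\tfrac{127}{128}\cdot\tfrac{63}{64}\prod_{p\ge5}(1-p^{-5})(1-p^{-6})>0.93.$$

In the following table, $B$ is a lower bound for $A_md_i^{-m}\sum r(N)e^{m-1}$, summed over the listed $N$. Here $m$ is the rank of $M$ minus one.

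| Type of $M$ | $d_i,d_j$ | $N$ | $r(N)$ | $e$ | $B$ |
|---|---|---|---|---|---|
| $(6,24)^-$ | 17, 17 | 1, 25, 49, 73 | 1, 1, 3, 2 | 12, 11, 10, 9 | 1.44 |
| $(7,25)$ | 24, 24 | 1, 76, 151 | 1, 2, 2 | 23, 20, 17 | 1.55 |
| $(8,23)$ | 25, 25 | 4, 27 | 1, 1 | 27, 26 | 1.30 |
| $(8,27)^+$ | 25, 25 | 4, 31, 112, 139, 193, 247 | 1, 2, 2, 2, 2, 4 | 23, 22, 19, 18, 16, 14 | 1.12 |
| $(9,26)$ | 27, 27 | 1, 27, 79, 157, 183 | 1, 1, 2, 2, 2 | 28, 27, 25, 22, 21 | 0.942 |
| $(9,26)$ | 27, 23 | 49, 75, 127 | 3, 1, 2 | 22, 21, 19 | 0.233 |
| $(9,26)$ | 23, 27 | 49, 75, 127 | 3, 1, 2 | 22, 21, 19 | 0.841 |
| $(10,21)^-$ | 26, 26 | 4, 25, 67 | 1, 1, 2 | 32, 31, 29 | 1.46 |
| $(11,16)$ | 21, 21 | 9, 25, 57 | 1, 1, 2 | 27, 26, 24 | 1.19 |
| $(12,11)$ | 16, 16 | 3, 25 | 1, 1 | 23, 21 | 1.30 |
| $(13,5)$ | 11, 11 | 1 | 1 | 24 | 63 |
| $(14,2)$ | 5, 5 | 1 | 1 | 12 | 287 |

Every type except $(9,26)$ uses a single family, and the density bounds give $W>1$. For $(9,26)$, give $\mathcal V(27)$ weight 3 and $\mathcal V(23)$ weight 2. Then (3) follows from
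$$0.93\,(3\cdot0.942+2\cdot0.233)>3,\qquad0.93\cdot3\cdot0.841>2.$$
By §6.1, each $d_i$ is admissible, and each complement has a type treated earlier, including its sign. So all types in the table are good.

For $M=I_{n,1}$ with $n=5,6,\dots,14$, use $\mathcal V(d')$ with
$$d'=17,\ 24,\ 25,\ 23,\ 26,\ 21,\ 16,\ 11,\ 5,\ 2,$$
respectively. The complements have type $(n,d')$, with sign $-$ when $3\mid d'$, so they are good. The term $b=0$ of (4) alone gives $W\ge0.79\,A_nd'^{\,n-2}/6>5$. This proves Theorem A for $n\le14$.

### 6.5. Dimension 15

We need four more types of Lorentzian lattices. The subscript denotes the rank.

| Type | $P_{12}$ | $P_{13}$ | $P_{14}$ | $P_{15}$ |
|---|---|---|---|---|
| $M^\vee/M$ | $(E/2)^2\oplus E/3$ | $(E/2)^3$ | $(E/2)^2$ | $E/2$ |

For $P_{12}$ we require the generators of $E/3$ to have norm $1/3$ mod $\mathbb Z$. The 2-parts are nondegenerate Hermitian spaces over $\mathbb F_4$. A Hermitian plane over $\mathbb F_4$ has nine nonzero isotropic vectors.

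The minimal number of generators of the 2-part is the dimension of the radical of $M/2M$. The subspace $K_v/2K_v$ is the kernel of $\langle\cdot,v\rangle$ mod 2. This gives two rules for passing from $M$ to $K_v$:

- If the class of $v$ has nonzero 2-part, then $\langle\cdot,v\rangle$ is nonzero on the radical. The number of generators drops by one.
- If $v\in M$ has norm 2 and is primitive in $M^\vee$, then $v$ mod 2 is isotropic and lies outside the radical. The number of generators rises by one.

Together with (1), these rules identify the complements below.

**Type $P_{12}$.** Take $t=4/3$, and take the classes whose 2-part is nonzero isotropic and whose 3-part is a generator. The complements have type $(11,16)$.

Let $\beta=b/6$ with $|b|^2=1$ or $7$, so that $e=21$ or $19$. This determines the 3-part of $c'$. It leaves two choices for the 2-part, because the six isotropic vectors not orthogonal to a given one are spread equally over the three nonzero products. Hence
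$$W\ge0.93\,A_{11}\,\frac{2\cdot21^{10}+4\cdot19^{10}}{16^{11}}>1.2.$$

**Type $P_{13}$.** Take $t=3/2$ and all classes of norm $1/2$. The complements have determinant 12. As in §6.1, their 3-part has a generator of norm $-1/t\equiv1/3$, so they have type $P_{12}$.

Let $\beta$ be a unit multiple of $1/2$, so that $e=16$. This determines the component of $c'$ along the class of $v$. The orthogonal component can be any of the ten vectors of norm zero in a Hermitian plane. Hence
$$W\ge0.93\,A_{12}\,\frac{10\cdot16^{11}}{12^{12}}>2.$$

**Types $P_{14}$ and $P_{15}$, and the lattice $I_{15,1}$.** Take $t=2$ and the zero class. The complements have types $P_{13}$, $P_{14}$ and $P_{15}$, respectively. The term $\beta=0$ gives
$$W\ge0.93\,\frac{A_m2^{m-1}}{6\cdot2^{16-m}}>3\qquad(m=13,14,15).$$

By Propositions 6 and 8, these lattices are successively good. This proves Theorem A. ∎

## 7. Proof of Theorem B

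We now use the conventions of [B2]. Put $\varpi=1+i$, and let $D=\{x\in\mathbb Z[i]^2:\varpi\mid x_1+x_2\}$. Then $L=D^4\perp\Pi$, where the hyperbolic cell $\Pi$ has norm $h(a,b)=2\operatorname{Re}(\bar a\bar\varpi b)$. The *roots* are the vectors of norm 2. Let $R$ be the reflection group, a normal subgroup of $\operatorname{Aut}L$. We use two results of [B2].

1. $R$ is transitive, up to units, on the primitive null vectors orthogonal to no root. Each such vector lies in the cell of a splitting $L\cong\mathsf{BW}\perp\Pi$ (Lemma 4.3).
2. For either splitting of $L$, the map acting by $i$ on $\Pi$ and trivially on $\Pi^\perp$ lies in $R$ (proof of Lemma 3.9, with Corollary 3.10).

The group $\operatorname{Aut}D$ is the reflection group $G_8$, of order 96. So $R$ contains $(\operatorname{Aut}D)^4$, and hence the scalars.

**Step 1. The involution $\tau$ exchanging the first two copies of $D$ lies in $R$.**

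Put $s=(-1,-1)\in\Pi$. For $k=1,2$, take $d_k=(-\varpi,0)$ and $c_k=(-1,1)$ in the $k$-th copy of $D$. Let $b_k$ be the sum of $(0,\varpi)$ in that copy and $(-1,0)\in\Pi$. The $i$-reflections in
$$d_1,\ c_1,\ b_1,\ s,\ b_2,\ c_2,\ d_2$$
satisfy the braid relations of type $A_7$ [B2, §5].

The Garside element reverses this chain of root lines. So it exchanges the first two copies of $D$. It fixes the other two copies pointwise, and therefore preserves $\Pi$. On $\Pi$ it preserves the line of $s$, so it acts there as a scalar times a power of the reflection in $s$. By (2), $\tau\in R$.

**Step 2. The involution $\tau$ fixes a primitive null vector orthogonal to no root.**

Let $x=(1,2+i)\in D$, which has norm 6, and let $q=3+2i$. Then $z=(x,x,x,x;\,q,-12)$ is primitive, null and fixed by $\tau$. Suppose that a root $r=(y_1,\dots,y_4;a,b)$ is orthogonal to $z$.

If $q\mid a$, subtract a multiple of $z$ to make $a=0$. Then exactly one $y_j$ is nonzero, and it is a root of $D$. Orthogonality makes $|\langle x,y_j\rangle|^2$ divisible by 26. It is at most 12, so it vanishes. But the roots of $D$ are the unit multiples of $(\varpi,0)$, $(0,\varpi)$ and $(1,i^k)$, and none is orthogonal to $x$.

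If $q\nmid a$, the vectors $w_j=qy_j-ax$ are nonzero, and $\sum h(w_j)=h(qr-az)=26$. They lie in the even lattice $\mathbb Z[i]x+qD$, which has determinant 26. Any $w$ in this lattice not proportional to $x$ satisfies $6h(w)\ge26$, so the minimal norm is 6. The four norms are therefore $6,6,6,8$.

Let $w,w'$ be two of these vectors, of norms 6 and 8. They are not proportional, so $48-|\langle w,w'\rangle|^2\ge26$. Then $h(w-w')\le14+2\sqrt{22}<26$. This is impossible, since $0\ne w-w'\in qD$.

**Step 3. The stabilizer of $z$ lies in $R$.**

We use a normal subgroup argument, as Basak did for the 13-dimensional example [B1]. By (1), the stabilizer is $\mathbb T\rtimes A$, where $\mathbb T$ is the Heisenberg group of translations and $A=\operatorname{Aut}\mathsf{BW}$.

The group $A$ is the centralizer of $i$ in the automorphism group $2^{1+8}_+.\Omega_8^+(2)$ of the real Barnes–Wall lattice [CS]. The scalar $i$ acts trivially on $\mathsf{BW}^\vee/\mathsf{BW}$, so it lies in $2^{1+8}_+$. Hence
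$$A=(4\circ2^{1+6}).Sp_6(2),$$
with $Sp_6(2)$ acting naturally on $(4\circ2^{1+6})/\langle i\rangle=\mathbb F_2^6$.

Let $A_0\trianglelefteq A$ be the image of $R\cap\operatorname{Stab}(z)$. It contains $i$, by (2) and because $R$ contains the scalars. It also contains the image of $\tau$, which has real trace 8 and so lies outside $2^{1+8}_+$. Since $Sp_6(2)$ is simple, $A_0$ maps onto it. Taking commutators with $\mathbb F_2^6$ then shows that $A_0=A$.

The group $\operatorname{Aut}D$ acts diagonally on $\mathsf{BW}\subset(\varpi^{-1}D)^4$, and it contains an element $g$ with $g^2-g+1=0$. Lift $g$ to $R\cap\operatorname{Stab}(z)$ and take commutators with $\mathbb T$. Since $g-1$ is invertible, $R$ contains a translation over every vector of $\mathsf{BW}$. The commutator of translations over two vectors with inner product $\varpi$ generates the centre of $\mathbb T$ [B2, 3.8]. So $\mathbb T\subset R$.

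Thus $R$ contains the scalars and the stabilizer of $z$. By (1), $R=\operatorname{Aut}L$. ∎
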